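\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cg}{\check g}
\newcommand{\ck}{\check k}
\newcommand{\cu}{\check u}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
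\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The threshold for localization]{The threshold for localizing solutions of the Einstein constraint equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cones in the gluing theorem of Carlotto and Schoen can be replaced by horns of width $w(r)$, provided that $\int^\infty r^2w^{-n-1}\,dr<\infty$. The condition is sharp without any decay assumption: if the integral diverges and $w$ is mildly regular, a complete spin manifold of non-negative scalar curvature that is Euclidean outside the horn is $\R^n$. We also characterize the convex sets in which asymptotically flat vacuum data can be localized.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A vacuum initial data set in General Relativity is a Riemannian manifold $(M^n,g)$, $n\geq3$, with a symmetric tensor $k$ such that
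\begin{equation}\label{eq:con}
R_g+(\tr_gk)^2-|k|_g^2=0,\qquad \Div_g\big(k-(\tr_gk)g\big)=0 .
\end{equation}
For $k=0$ this reads $R_g=0$, and it becomes $R_g\geq 0$ if matter is allowed. By the Positive Mass Theorem \cite{SY79,Wit81}, the curvature of such a metric cannot be confined to a bounded part of Euclidean space. Carlotto and Schoen \cite{CS16} asked for the optimal way of confining it. They proved that any asymptotically flat solution of \eqref{eq:con} can be kept inside one cone and made trivial outside a slightly wider one, at the cost of two derivatives of the metric and of some decay.

These losses have since been removed, see Aretakis--Czimek--Rodnianski \cite{ACR21} and Mao--Tao \cite{MT22}. Le Floch and LeFloch \cite{LL23,LL26} control the glued solutions beyond the harmonic rate. All these localization theorems concern cones, and smaller regions are the subject of \cite[Open Problem 3.14]{Car21}. The best result we know there is also due to Mao and Tao, who constructed some small non-trivial solutions supported in the sectors $\{|x'|\leq x_n^{\kappa}\}$ for $\frac{3}{n+1}<\kappa<1$. This leaves open whether given data can be glued into such a sector, and whether the exponent belongs to the problem or to the method.

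\begin{problem}
In which regions of $\R^n$ can the gravitational field of an isolated system be localized?
\end{problem}

We answer this for two classes of regions. For horns of width $w(r)$ the condition is
\begin{equation}\label{eq:W}
\int_1^\infty\frac{r^2}{w(r)^{n+1}}\,dr<\infty .
\end{equation}
Under \eqref{eq:W} the gluing of \cite{CS16} can be performed between any two nested horns, with no loss of derivatives (Theorem \ref{thm:horn}). Cones are the case $w(r)=r$. For an arbitrary convex set we give a necessary and sufficient condition in terms of the volume and the inradius of its intersections with large balls (Theorem \ref{thm:convex}). Two points deserve comment.

The first is that the obstruction does not come from asymptotic flatness. If \eqref{eq:W} fails and $w$ is mildly regular, then \textsl{no} complete spin manifold of non-negative scalar curvature other than $\R^n$ is Euclidean outside the horn (Theorem \ref{thm:rigid}). The part replacing the horn may have any topology and any behaviour at infinity. This distinguishes the result from the rigidity theorems under $C^0$ decay of \cite{MY26,CLW26}. In particular the exponent $3/(n+1)$ is sharp, and the endpoint is rigid.

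The second is that admissible regions can be very thin in high dimension. The cylinder $\R^m\times B^{n-m}$, $m<n$, satisfies our condition exactly when $m\geq5$. For $n\geq9$, any vacuum data can be localized in a slab while remaining asymptotically flat in the classical sense.

Section \ref{sec:thm} contains the statements. Section \ref{sec:prel} describes the gluing regions and the norms. The linear problem is solved in Section \ref{sec:lin} and the nonlinear one in Section \ref{sec:pic}. Section \ref{sec:rig} proves the rigidity theorem and can be read independently of Sections \ref{sec:prel}--\ref{sec:pic}.

\section{The gluing and rigidity theorems}\label{sec:thm}

\subsection{Initial data}\label{ss:data}
Fix an integer $l\geq2$, $\alpha\in(0,1)$ and $\frac{n-2}2<p\leq n-2$. Let $(M,\cg,\ck)$ be a solution of \eqref{eq:con} of class $C^{l,\alpha}\times C^{l-1,\alpha}$ with an end, identified with the exterior of a ball, on which
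\[
\cg-\delta=O^{l,\alpha}(|x|^{-p}),\qquad \ck=O^{l-1,\alpha}(|x|^{-p-1})
\]
in the usual weighted H\"older sense. The rest of $M$ is called the \textsl{core}. On the end we describe a pair $(g,k)$ by $u=(H,\pi)$, where
\[
H=(g-\delta)-\tr_\delta(g-\delta)\,\delta,\qquad \pi=k-(\tr_\delta k)\,\delta .
\]
Up to dimensional constants, the ADM energy and momentum are the limits of $\int_{|x|=r}\partial_bH^{ab}\nu_a$ and $\int_{|x|=r}\pi^{ab}\nu_b$. We write $f=O_m(r^{-q})$ if $\partial^if=O(|x|^{-q-i})$ for $i\leq m$.

\subsection{The size at infinity of a convex set}

\begin{definition}
Let $K\subset\R^n$ be an open convex set containing the origin. Let $V(r)$ and $w(r)$ be the volume and the inradius of $K\cap B_r$, and put
\[
\cQ(r)=\frac{r^4}{V(r)\,w(r)^2}.
\]
We call $K$ \textsl{admissible} if $\int_1^\infty\cQ(r)\,\frac{dr}r<\infty$.
\end{definition}

Convexity gives $V(2r)\leq2^nV(r)$ and $w(2r)\leq2w(r)$. Admissibility is invariant under dilations. The following necessary condition does not use the constraints.

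\begin{proposition}\label{pro:nec}
Let $g$ be a $C^2$ metric on the exterior of a ball, with $g=\delta$ outside $K$, whose ADM energy exists and is not zero.
\begin{enumerate}
\item If $g\to\delta$ at infinity and $\partial g\in L^2$, then $K$ is admissible.
\item If $g-\delta=O_2(r^{-q})$, then $\cQ(r)=O(r^{-q})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta_r=\eta(|x|/r)$, where $\eta$ decreases from $1$ to $0$ on $[1,2]$. Then $\int H^{ab}\partial_a\partial_b\eta_r$ is an average of the energy fluxes through spheres of radius between $r$ and $2r$. So, for large $r$,
\begin{equation}\label{eq:L1}
r^2\lesssim\int_{r\leq|x|\leq2r}|H| .
\end{equation}
By John's ellipsoid theorem, $K\cap B_{4r}$ lies in a slab of width $\lesssim w(r)$. We apply the Cauchy--Schwarz inequality in \eqref{eq:L1}, and then the Poincar\'e inequality of this slab to $(\eta_{2r}-\eta_{r/2})H$. This gives
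\[
\cQ(r)\lesssim\int_{r/2\leq|x|\leq4r}\big(|\partial H|^2+|x|^{-2}|H|^2\big).
\]
The integrand is summable at infinity by Hardy's inequality, which proves (1).

In case (2) we have $|H|\lesssim w(r)^2r^{-q-2}$ for $r\leq|x|\leq2r$. This is trivial if $w(r)\gtrsim r$, and otherwise follows from Taylor's formula at the nearest point outside $K$. Inserting it in \eqref{eq:L1} proves (2).
\end{proof}

\subsection{Horns}
A \textsl{profile} is a non-decreasing function $w:(0,\infty)\to(0,\infty)$ such that $w(r)/r$ is non-increasing and at most $1$. Profiles are $1$-Lipschitz. For $0<s<\pi$ we define the \textsl{horn}
\[
\cC_s=\{x\neq0:\ |x|\,\angle(x,e_n)<s\,w(|x|)\}.
\]
For $w(r)=r$ this is the cone of angle $s$.

\subsection{Statement of the theorems}

\begin{theorem}\label{thm:horn}
Let $w$ be a profile satisfying \eqref{eq:W}, let $0<s_1<s_2<\pi$ and $\epsilon>0$. Let $(M,\cg,\ck)$ be as in Subsection \ref{ss:data}, with the coordinates translated so that the data are centered at $ae_n$. For all large $a$ there is a solution $(\hat g,\hat k)\in C^{l,\alpha}_{loc}\times C^{l-1,\alpha}_{loc}$ of \eqref{eq:con} on $M$ such that
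\[
(\hat g,\hat k)=\begin{cases}(\cg,\ck)&\text{on the core and on }\cC_{s_1}\setminus B_\epsilon,\\ (\delta,0)&\text{on the end outside }\cC_{s_2}\cup B_\epsilon.\end{cases}
\]
On the end $\hat g\to\delta$ and $\partial\hat g,\hat k\in L^2$. For $i\leq l$, the tensors $\partial^i(\hat g-\delta)$ and (if $i\geq1$) $\partial^{i-1}\hat k$ are $O\big((r^{-p}+rw^{1-n})w^{-i}\big)$ as $r=|x|\to\infty$. The ADM energy-momentum of $(\hat g,\hat k)$ exists and tends to that of $(\cg,\ck)$ as $a\to\infty$. If $\ck=0$ then $\hat k=0$.
\end{theorem}

For $w(r)=r$ this is the main theorem of \cite{CS16}, without loss of decay or regularity.

\begin{theorem}\label{thm:convex}
An open convex set $K\ni0$ is admissible if and only if the following holds. For all data as in Subsection \ref{ss:data} and all large $\lambda$, there is a solution $(\hat g,\hat k)\in C^{l,\alpha}_{loc}\times C^{l-1,\alpha}_{loc}$ of \eqref{eq:con} on $M$ such that:
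\begin{enumerate}
\item $(\hat g,\hat k)=(\cg,\ck)$ on the core and for $|x|\leq c\lambda$, where $c=c(K)>0$;
\item $(\hat g,\hat k)=(\delta,0)$ on the end outside $\lambda K$;
\item on the end $\hat g\to\delta$ and $\partial\hat g,\hat k\in L^2$;
\item its ADM energy-momentum exists and tends to that of $(\cg,\ck)$ as $\lambda\to\infty$.
\end{enumerate}
If $\cQ(r)=O(r^{-q})$ with $q>0$, one can arrange that $\hat g-\delta=O_2(r^{-q})$ and $\hat k=O_1(r^{-q-1})$.
\end{theorem}

The last rate is optimal by Proposition \ref{pro:nec}. For $K=\R^m\times B^{n-m}$ with $m<n$ we have $\cQ\simeq r^{4-m}$. In a slab the rate is therefore $n-5$, which exceeds $(n-2)/2$ exactly when $n\geq9$. The argument that excludes slabs in \cite[Section 2.2]{CS16} assumes the rate $n-2$.

\begin{theorem}\label{thm:rigid}
Let $w$ be a profile such that $r^{-\beta}w(r)$ is eventually non-increasing for some $\beta<1$, and suppose that \eqref{eq:W} fails. Let $(M^n,g)$ be a complete connected spin manifold without boundary, with $g\in C^3$ and $R_g\geq0$. If an open subset of $M$ is isometric to $\R^n\setminus\overline{\cC_s}$, then $(M,g)$ is isometric to $\R^n$.
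\end{theorem}

\begin{corollary}
Let $w$ be a profile such that $r^{-\beta}w(r)$ is eventually non-increasing for some $\beta<1$. There is a non-flat complete $C^3$ metric on $\R^n$ with $R_g\geq0$ and $g=\delta$ outside $\cC_s$ if and only if \eqref{eq:W} holds. In that case there is a scalar-flat one.
\end{corollary}

\begin{proof}
Necessity is Theorem \ref{thm:rigid}. For sufficiency, apply Theorem \ref{thm:horn} with small $s_2$ and $\epsilon$ to a non-flat, scalar-flat, asymptotically flat metric on $\R^n$, and translate by $e_n$.
\end{proof}

In $\R^3$, for example, the width $r^{3/4}(\log r)^b$ is possible exactly when $b>1/4$.

\begin{remark}
For general convex sets we prove necessity only under the condition (3) of Theorem \ref{thm:convex}, and some restriction is needed. Let $n\in\{4,5\}$ and let $b\geq0$ be a bump function. The metric $|dx'|^2+f^2dx_n^2$, with $f=1+b(x_n)(1+|x'|^2)^{(3-n)/2}$, has scalar curvature $-2f^{-1}\Delta_{x'}f\geq0$ and is Euclidean outside a non-admissible slab. Metrics of this form occur in the pp-wave examples of Huang and Lee \cite{HL24}, where the bound $n\geq9$ also appears. We do not know whether slabs are the only such exceptions.
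\end{remark}

\section{Some preliminaries}\label{sec:prel}

\subsection{Chains of cells}
Both gluing theorems use a transition region of the following type.

\begin{definition}
A \textsl{chain} consists of compact path-connected sets $\Gamma_j\subset\R^n$ and numbers $0<w_1\leq w_2\leq\dots$ as follows. Put
\[
Z_j=\Gamma_j+B_{w_j},\quad d_j=\diam Z_j,\quad V_j=|Z_j|,\quad\varrho_j=\diam(Z_1\cup\dots\cup Z_j),\quad\Omega=\bigcup_jZ_j .
\]
We require, for some constant $\Lambda$:
\begin{itemize}
\item[(C1)] each of $w_j,d_j,V_j$ changes by a factor of at most $\Lambda$ from $j$ to $j+1$, and $\dist(Z_i,Z_j)\geq w_j$ if $|i-j|>\Lambda$;
\item[(C2)] $|(\Gamma_j\cap\Gamma_{j+1})+B_{w_j}|\geq V_j/\Lambda$;
\item[(C3)] each $\Gamma_j$ is either convex or \textsl{round}, meaning that $d_j\leq\Lambda w_j$.
\end{itemize}
The \textsl{cost} of the chain is $\mathcal W=\sum_j\varrho_j^2d_j^2/(V_jw_j^2)$.
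\end{definition}

\subsection{Functional spaces}
For $u=(H,\pi)$, and for a pair $F$ consisting of a function and a vector field, set
\begin{gather*}
|u|_{x,\rho}=\|H(x+\rho\,\cdot)\|_{C^{l,\alpha}(B_1)}+\rho\|\pi(x+\rho\,\cdot)\|_{C^{l-1,\alpha}(B_1)},\\
|F|_{x,\rho}=\rho^2\|F(x+\rho\,\cdot)\|_{C^{l-2,\alpha}(B_1)}.
\end{gather*}
Let $|\cdot|_j=\sup_{x\in Z_j}|\cdot|_{x,w_j}$ and
\[
\|u\|_X^2=\sum_j\frac{V_j}{w_j^2}|u|_j^2,\qquad\|F\|_Y=\sum_j\frac{V_j}{w_j^2}|F|_j .
\]
The Banach spaces $X$ and $Y$ consist of the $u$ and $F$ on $\R^n$ of this local regularity and finite norm which vanish, with all their derivatives, outside $\Omega$. We have
\[
\int_\Omega\big(|\partial H|^2+|\pi|^2\big)\lesssim\|u\|_X^2,\qquad\int_\Omega|F|\lesssim\|F\|_Y .
\]
Since $V_j/w_j^2\gtrsim w_1^{n-2}$, also $\sum_j|u|_j^2\lesssim\|u\|_X^2$.

\subsection{The constraint operator}
As in \cite{MT22,MOT23}, we write \eqref{eq:con} as
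\[
Pu=N(u),\qquad Pu=(\partial_a\partial_bH^{ab},\partial_b\pi^{ab}).
\]
Here $N(u)$ is a sum of terms $H\partial^2H$, $\partial H\partial H$, $\pi\pi$, $H\partial\pi$ and $\pi\partial H$, with coefficients depending smoothly on $H$. For $|u|_j$ and $|u'|_j$ small, scaling gives
\begin{equation}\label{eq:N}
|N(u)-N(u')|_j\lesssim(|u|_j+|u'|_j)\,|u-u'|_j .
\end{equation}
The kernel $\cK$ of the formal adjoint $P^*$ consists of the pairs formed by an affine function and a Euclidean Killing field.

\subsection{Outline of the proof}
A source can be removed locally, except for its moments against $\cK$. These must be carried to infinity inside $\Omega$. We carry them along random paths, so that they spread evenly over each cell. The resulting right inverse $Y\to X$ has norm $\lesssim\mathcal W^{1/2}$, and $N$ maps $X$ quadratically to $Y$. No room in the exponents is needed, which is why the exact threshold is reached.

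Solving the linearized constraints by averaging over curves is the method of \cite{MT22,IMOT25}. Our discrete version follows the treatment of the divergence equation on John domains in \cite{ADM06,DRS10}.

\section{Solving the linear problem}\label{sec:lin}

\subsection{The problem in a ball}

\begin{lemma}\label{lem:ball}
There is a bounded linear map that assigns to each $F\in C^{l-2,\alpha}$, supported in $\overline{B_1}$ and orthogonal to $\cK$, a solution $u\in C^{l,\alpha}\times C^{l-1,\alpha}$ of $Pu=F$ supported in $B_2$.
\end{lemma}

\begin{proof}
A $C^{m,\alpha}$ function of mean zero supported in a ball is the divergence of a $C^{m+1,\alpha}$ field supported in a slightly larger ball, with linear and bounded dependence (compare \cite{Bog79}). To see this, cut off the gradient of its Newtonian potential and remove the smooth error by the Poincar\'e lemma with compact supports. If the function is orthogonal to all affine functions, the field has mean zero. We can then repeat the step and symmetrize, which solves $\partial_a\partial_bH^{ab}=f$.

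If the vector field $E$ is orthogonal to the Killing fields, then $s^{ab}=\int x^bE^a$ is symmetric. For a bump function $\phi$ of integral one, $E^a+\partial_b(s^{ab}\phi)$ is orthogonal to affine functions. So it equals $\partial_b\partial_cH_a^{bc}$ with $H_a\in C^{l,\alpha}$ symmetric. Then
\[
\pi^{ab}=\partial_c\big(H_a^{bc}+H_b^{ac}-H_c^{ab}\big)-s^{ab}\phi
\]
solves $\partial_b\pi^{ab}=E^a$. This symmetrization is the one used in \cite{MT22}.
\end{proof}

\subsection{Transport along a chain}

\begin{proposition}\label{pro:S}
For every chain there is a linear operator $S$ on $Y$ such that $PSF=F$, $SF$ vanishes with its derivatives outside $\Omega$, and
\begin{equation}\label{eq:S1}
|SF|_j\lesssim\frac{\varrho_jd_j}{V_j}\|F\|_Y .
\end{equation}
In particular $\|SF\|_X\lesssim\mathcal W^{1/2}\|F\|_Y$.

Suppose moreover that all cells are round. Let $0\leq\eta_j\leq1$ equal $1$ on $Z_i$ for $i<j-\Lambda$ and $0$ on $Z_i$ for $i>j+\Lambda$. Then
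\begin{equation}\label{eq:S2}
|SF|_j\lesssim\max_{|i-j|\leq C}|F|_i+w_j^{2-n}\sup\Big\{\int\eta_jF\cdot z:\ z\in\cK,\ \sup_{Z_j}|z|\leq1\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
\textsl{Step 1: a Whitney cover.} The function
\[
\rho(x)=\tfrac1{100}\min\Big\{\dist(x,\Omega^c),\ \inf_j\big(w_j+\dist(x,Z_j)\big)\Big\}
\]
is $\frac1{100}$-Lipschitz. On $Z_j$ it is comparable to $\min\{\dist(x,\Omega^c),w_j\}$. Cover $\Omega$ by balls $B$ of center $x_B$ and radius $\rho_B=\rho(x_B)$, such that the balls $10B\subset\Omega$ have bounded overlap. Take a subordinate partition of unity $\zeta_B$ with $|\partial^i\zeta_B|\lesssim\rho_B^{-i}$.

Choose $j(B)$ with $x_B\in Z_{j(B)}$. Since $F$ vanishes with its derivatives on $\Omega^c$, Taylor's formula gives
\begin{equation}\label{eq:FB}
|\zeta_BF|_{x_B,\rho_B}\lesssim(\rho_B/w_j)^{l+\alpha}|F|_j,\qquad j=j(B).
\end{equation}
Let $m_B\in\cK^*$ be the functional $z\mapsto\int\zeta_BF\cdot z$. For $m\in\cK^*$ put $\|m\|_B=\sup\{m(z):\sup_B|z|\leq1\}$. Let $\beta_B(m)$ be the unique representative of $m$ in $\phi_B\cK$, where $\phi_B\geq0$ is a fixed bump function rescaled to $B$. Then $|\beta_B(m)|_{x_B,\rho_B}\lesssim\rho_B^{2-n}\|m\|_B$.

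\textsl{Step 2: paths.} Let $z_1,z_2,\dots$ be independent random points, with $z_j$ uniform in a maximal $w_j$-separated subset of $\Gamma_j\cap\Gamma_{j+1}$. By (C2) this subset has $\gtrsim V_j/w_j^n$ elements.

The path of a ball $B$ with $j(B)=j$ starts with the segment from $x_B$ to a nearest point $y_B\in\Gamma_j$, which we call its \textsl{radial leg}. The next legs go from $y_B$ to $z_j$ in $\Gamma_j$, from $z_j$ to $z_{j+1}$ in $\Gamma_{j+1}$, and so on. In convex cells the legs are segments.

Assign to each endpoint of a leg a ball containing it, using $B$ for the starting point. Replace each leg by a string of distinct balls that meet it and join the balls of its endpoints, with consecutive balls intersecting. The string is chosen to depend only on the leg. Let $n_B(B',B'')\lesssim1$ be the expected number of steps from $B'$ to $B''$ in the resulting walk, and put
\[
M_{B'B''}=\sum_Bn_B(B',B'')\,m_B .
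\]
The walk tends to infinity, so $\sum_{B''}\big(n_B(B',B'')-n_B(B'',B')\big)$ is $1$ if $B'=B$ and $0$ otherwise. Hence
\[
F=\sum_B\big(\zeta_BF-\beta_B(m_B)\big)+\sum_{B',B''}\big(\beta_{B'}(M_{B'B''})-\beta_{B''}(M_{B'B''})\big).
\]
Each summand is orthogonal to $\cK$ and supported in $5B$ or $5B'$. We solve for each by Lemma \ref{lem:ball}, and let $SF$ be the sum of the solutions.

If $\rho\lesssim w_j$, a solution supported in a ball of radius $10\rho$ and of norm $A(\rho/w_j)^{l+\alpha}$ at scale $\rho$ has norm $\lesssim A$ at scale $w_j$. By bounded overlap, the same bound holds for a sum of such solutions. The sum also vanishes with its derivatives outside $\Omega$. So by \eqref{eq:FB} the first sum contributes $\lesssim A_j:=\max_{|i-j|\leq C}|F|_i$ to $|SF|_j$.

\textsl{Step 3: radial legs.} Fix $B'$ and let $j=j(B')$. Since $B(y_B,w_{j(B)})\subset\Omega$, each point $y$ on the radial leg of $B$ has $\rho(y)\gtrsim|y-x_B|$. So if this leg meets $B'$, then $B\subset CB'$. By \eqref{eq:FB}, radial legs contribute $\lesssim\rho_{B'}^{n-2}(\rho_{B'}/w_j)^{l+\alpha}A_j$ to $\|M_{B'B''}\|_{B'}$. They therefore contribute $\lesssim A_j$ to $|SF|_j$. Note that $A_j$ is bounded by the right side of \eqref{eq:S1}, because $\varrho_jd_j\geq w_j^2$.

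\textsl{Step 4: the other legs.} These meet $B'$ only if $\rho_{B'}\simeq w_j$ and they lie in a cell $\Gamma_i$ with $|i-j|\leq C$. In that case $\|m_B\|_{B'}\lesssim(\varrho_j/w_j)\int|\zeta_BF|$.

Let $Z$ be the $Cw_j$-neighbourhood of $\Gamma_i$, so that $|Z|\lesssim V_j$. We claim that
\begin{equation}\label{eq:seg}
\big|\{(y,z)\in Z\times Z:\ \dist(x_{B'},[y,z])\leq Cw_j\}\big|\lesssim V_j\,d_j\,w_j^{n-1}.
\end{equation}
For such a pair, $(1-s)y+sz\in B(x_{B'},2Cw_j)$ for a set of $s\in[0,1]$ of measure $\gtrsim w_j/d_j$. For fixed $s$, the pairs with this property have measure $\lesssim w_j^nV_j$: integrate first in the variable whose coefficient is at least $1/2$. Fubini's theorem gives \eqref{eq:seg}.

We now thicken the endpoints of the legs to balls of radius comparable to $w_j$. By \eqref{eq:seg} and the cardinality bound in Step 2,
\begin{gather*}
\mathbb P(\text{the leg from }z_{i-1}\text{ to }z_i\text{ meets }B')\lesssim d_jw_j^{n-1}/V_j,\\
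\sum_{j(B)=i}|B|\;\mathbb P(\text{the leg from }y_B\text{ to }z_i\text{ meets }B')\lesssim d_jw_j^{n-1}.
\end{gather*}
For round cells both bounds are trivial. We combine the first with $\int|F|\lesssim\|F\|_Y$ and the second with $\int|\zeta_BF|\lesssim|B|\,\|F\|_Y/V_{j(B)}$. These legs then contribute $\lesssim w_j^{n-2}\varrho_jd_jV_j^{-1}\|F\|_Y$ to $\|M_{B'B''}\|_{B'}$, which proves \eqref{eq:S1}.

Finally, $n_B(B',B'')$ has the same value $n_0\lesssim1$ for all $B$ with $j(B)<j-C$, and vanishes if $j(B)>j+C$. If all cells are round, $M_{B'B''}$ therefore differs from the functional $z\mapsto n_0\int\eta_jF\cdot z$ by $O(w_j^{n-2}A_j)$. This proves \eqref{eq:S2}.
\end{proof}

By construction, $S$ treats the two components of $P$ separately.

\section{The Picard scheme}\label{sec:pic}

\subsection{Iterative solution}
Fix a chain of finite cost. Let $\chi$ be a smooth function that is locally equal to $0$ or $1$ near $\Omega^c$, with $|\partial^i\chi|\lesssim w_j^{-i}$ on $Z_j$.

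\begin{proposition}\label{pro:pic}
Let $\cu$ be defined on $\R^n$, with $F=[P,\chi]\cu\in Y$. If $\eps=\|\cu\|_X+\|SF\|_X$ is small enough, there is $v\in X$ such that $\hat u=\chi\cu+v$ satisfies
\[
P\hat u-N(\hat u)=\chi\big(P\cu-N(\cu)\big).
\]
Moreover $\|\hat u\|_X\lesssim\eps$, $\int_\Omega|N(\hat u)|\lesssim\eps^2$ and $|v+SF|_j\lesssim\eps^2\varrho_jd_j/V_j$.
\end{proposition}

\begin{proof}
It suffices to solve $v=-SF+S\big(N(\chi\cu+v)-\chi N(\cu)\big)$. The last bracket vanishes with its derivatives outside $\Omega$. On the ball $\|v\|_X\leq2\eps$, \eqref{eq:N} and the Cauchy--Schwarz inequality show that it has norm $\lesssim\eps^2$ in $Y$ and Lipschitz constant $\lesssim\eps$. The contraction principle and \eqref{eq:S1} give the result.
\end{proof}

\begin{remark}\label{rem:loc}
On $Z_j$, the tensor $SF$ depends only on the restriction of $F$ to the cells $Z_i$ with $i\leq j+C$. So $SF$ is defined, and \eqref{eq:S2} and Proposition \ref{pro:pic} remain valid, even if $\|F\|_Y=\infty$. Also, if $\check\pi=0$ then all iterates have $\pi=0$.
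\end{remark}

\subsection{Gluing between horns}

\begin{proof}[Proof of Theorem \ref{thm:horn}]
Let $s=(s_1+s_2)/2$, $t_0=0$, $t_1=1$ and $t_{j+1}=t_j+w(t_j)$. For a small constant $c$, set
\[
\Gamma_j=\partial\cC_s\cap\{t_{j-1}\leq|x|\leq t_j\},\qquad w_j=c\,w(t_j).
\]
These sets are path-connected because $n\geq3$, and they form a chain of round cells. Its cost is comparable to $\sum t_j^2w_j^{-n}$, which is finite by \eqref{eq:W}.

Moving a point $y\in\partial\cC_s$ by $O(c\,w(|y|))$ changes $|y|\angle(y,e_n)/w(|y|)$ by $O(c)$. So for small $c$ we have $\Omega\subset(\cC_{s_2}\setminus\cC_{s_1})\cup B_\epsilon$. Take $\chi$ equal to the indicator function of $\cC_s$ near $\Omega^c$.

Extend $\cu$ to $\R^n$ before translating it. Then $|P\cu|\lesssim(1+|x-ae_n|)^{-2p-2}$, which is integrable. Put $\ell_j=w(t_j)+|t_j-a|$. The $w_j$-neighbourhood of $Z_j$ is at distance $\gtrsim\ell_j$ from $ae_n$. Hence $|\cu|_j+|F|_j\lesssim\ell_j^{-p}$, where $F=P(\chi\cu)-\chi P\cu$. Since $w$ is $1$-Lipschitz,
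\begin{equation}\label{eq:sum}
\sum_jw_j^{n-2}\ell_j^{-2p}\lesssim\int_\R\max\{w(a),|t-a|\}^{n-3-2p}\,dt\lesssim w(a)^{n-2-2p}.
\end{equation}
This tends to zero as $a\to\infty$, because \eqref{eq:W} forces $w\to\infty$. So $\|\cu\|_X\to0$.

Next we apply \eqref{eq:S2}, with $\eta_j$ a radial cutoff that drops from $1$ to $0$ on $t_j\leq|x|\leq t_{j+1}$. For $z\in\cK$ with $\sup_{Z_j}|z|\leq1$,
\[
\int\eta_jF\cdot z=\int\chi\cu\cdot P^*(\eta_jz)-\int\eta_j\chi P\cu\cdot z .
\]
The first integrand is supported within distance $Cw_j$ of $Z_j$, and is $\lesssim w_j^{-2}|\check H|+w_j^{-1}|\check\pi|$. Since $p+1<n$, its integral is $\lesssim w_j^{n-2}\ell_j^{-p}$. In the second integral $|z|\lesssim t_j/w_j$. Therefore
\[
|SF|_j\lesssim\ell_j^{-p}+\mu_j\,t_jw_j^{1-n},\qquad\mu_j=\int_{|x|\leq t_{j+1}}|P\cu| .
\]
The $\mu_j$ are uniformly bounded, and each tends to zero as $a\to\infty$. By \eqref{eq:sum} and dominated convergence, $\|SF\|_X\to0$.

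Proposition \ref{pro:pic} and Remark \ref{rem:loc} now give $\hat u$, with $|\hat u|_j\lesssim\ell_j^{-p}+t_jw_j^{1-n}$. It equals $\cu$ on a ball $B_*$ of radius $\simeq w(a)$ about $ae_n$, so it defines a solution on $M$ with the stated support and decay. Since $P\hat u$ and $P\cu$ are integrable, the divergence theorem shows that both energy-momenta exist. They differ by at most $C\int_{\R^n\setminus B_*}(|N(\hat u)|+|N(\cu)|)$, which tends to zero.
\end{proof}

\subsection{Gluing in convex sets}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
If (1)--(4) hold for some data of positive energy, then $K$ is admissible by Proposition \ref{pro:nec}.

Conversely, let $K$ be admissible. After a dilation, $B_{10}\subset K$. As $K$ is unbounded, there is a unit vector $e$ with $K+te\subset K$ for all $t\geq0$. For $j\geq2$ let $y_j$ be the center of a largest ball in $K_j=K\cap B_{2^j}$. Put
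\[
G_j=\tfrac12(\overline{K_j}+y_j)+2^{j+2}e,\qquad\Gamma_j=\operatorname{conv}(G_j\cup G_{j+1}),\qquad w_j=w(2^j)/8 .
\]
By convexity, $G_j+B_{4w_j}\subset K_j+2^{j+2}e$. Hence $Z_j\subset K\cap B_{10\cdot2^j}\cap\{x\cdot e\geq3\cdot2^j\}$. Also $|G_{j+1}|=2^{-n}V(2^{j+1})$, so $V_j\simeq V(2^j)$ and (C2) holds.

Let $w_1=1/4$, and let $\Gamma_1$ be the sphere $\{|x|=2\}$ together with a segment from $2e$ to $G_2$. We obtain a chain in $K\setminus B_{7/4}$, of cost $\lesssim\sum_j\cQ(2^j)<\infty$. Take $\chi=1$ on $B_{15/8}$ and $\chi=0$ outside $B_{17/8}$.

Let $\cu_\lambda=(\check H(\lambda x),\lambda\check\pi(\lambda x))$, cut off between $|x|=3$ and $|x|=4$. It solves the constraints on $\supp\chi\setminus B_{1/2}$, and
\[
\|\cu_\lambda\|_X+\|[P,\chi]\cu_\lambda\|_Y\lesssim\lambda^{-p}.
\]
Proposition \ref{pro:pic} applies with $\eps\lesssim\lambda^{-p}$, and scaling back gives (1)--(3). By the divergence theorem on $\{|x|>\lambda\}$, the energy-momentum changes by $O(\lambda^{n-2-2p})$, which gives (4).

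Finally, by \eqref{eq:S1}, $\partial^i(\hat g-\delta)$ and $\partial^{i-1}\hat k$ are $O(r^2V^{-1}w^{-i})$. For $i\leq2$ this is $O(\cQ(r)r^{-i})$.
\end{proof}

\section{Rigidity below the threshold}\label{sec:rig}

In this section, whose notation is independent of Sections \ref{sec:prel}--\ref{sec:pic}, we prove Theorem \ref{thm:rigid}. The guiding heuristic is the following. Carrying a mass $m$ through the horn at distance $r$ generates further mass of order $m^2r^3/w^{n+1}$ per dyadic scale, so $1/m$ would become negative if \eqref{eq:W} failed. To make this rigorous with no control inside the horn, we measure $m$ by harmonic spinors, following Witten \cite{Wit81}, and use only sources placed in the Euclidean region.

\subsection{Notation}
The complement of the closed horn is contractible, so the spin structure there is the standard one. Write $x=(x',t)$. After replacing $w$ by $\pi w$, the Euclidean set $E=\{|x'|>w(|x|)\}$ is part of $M$. Let
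\[
r_j=2^j,\qquad w_j=2w(2^{10}r_j),\qquad L_j=r_j/w_j,\qquad\tau_j=L_j^{-1/2}.
\]
We consider only $j\geq j_0$ with $j_0$ large. Then $w_j\leq w_{j+1}\leq2w_j$ and $L_{j+1}\geq2^{1-\beta}L_j$.

To work \textsl{at scale $j$} means to rescale so that $w_j=1$ and $r_j=L:=L_j$. We then often drop the index. Fix a smooth $u$ with $u=1$ on $(-\infty,1]$, $u'<0$ on $(1,2)$ and $u=0$ on $[2,\infty)$. At scale $j$, define
\begin{gather*}
u_j=u(|x|/L),\qquad\theta_j=1-u(|x'|-1),\qquad\chi_j=u(|x'|-3),\\
A_j=\{|x'|\geq4,\ L\leq|x|\leq2L\},\qquad T_j=\{1\leq|x'|\leq8,\ L/2\leq|t|\leq5L\},\\
Q_j=\{|x'|\geq1,\ L/4\leq\max(|x'|,|t|)\leq11L/2\}.
\end{gather*}
Still at scale $j$, let $G=(1-\Delta_g)^{-1}$ on $L^2(M)$ and $\sigma_j=G\mathbf 1_{T_j}$. Then $0<\sigma_j\leq1$, $\int\sigma_j^2\lesssim L$, and $\sigma_j$ is subharmonic outside $T_j$.

A function on $\{1\leq|x'|\leq2\}\times(t_1,t_2)$ can be \textsl{extended across the axis}, with its Dirichlet integral growing by a bounded factor. Indeed the annulus is connected, as $n\geq3$, and in each slice we apply a fixed extension operator that is bounded on $L^2$ and $H^1$ and preserves constants.

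Let $S$ be the spinor bundle and $S_0$ the Euclidean spinor module, with Clifford matrices $\gamma(X)$ and $\gamma_a=\gamma(e_a)$. We use sections of $\operatorname{Hom}(S_0,S)$, with $\la A,B\ra=\operatorname{Re}\tr(B^*A)/\dim S_0$. On $E$ these are matrix-valued functions, and the identity $I$ is parallel of norm one. Right multiplication by $\gamma_a$ is a skew-adjoint isometry. It commutes with Clifford multiplication $X\cdot{}$, with $\nabla$ and with the Dirac operator $D$.

Put $e(\psi)=|\nabla\psi|^2+\frac14R_g|\psi|^2$. The Lichnerowicz formula gives three facts:
\begin{itemize}
\item $\int|D\psi|^2=\int e(\psi)$ if $\psi$ has compact support;
\item $\Delta|\psi|^2=2e(\psi)$ where $D\psi=0$;
\item $-\Delta|\psi|\leq|D^2\psi|$ in the weak sense.
\end{itemize}
Let $\mathcal V$ be the completion of the compactly supported sections in the norm $\|D\psi\|_{L^2}$. Let $\mathcal D$ be the completion of the compactly supported functions in the Dirichlet norm. Since $E$ contains a solid cone, on which the Sobolev inequality holds, both embed in $H^1_{loc}$. The isometry $D:\mathcal V\to L^2$ is onto, because by completeness an $L^2$ solution of $D\psi=0$ is parallel, hence zero.

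We use the following \textsl{maximum principle}. Let $h\in\mathcal D$ be continuous and subharmonic outside a compact set $A$. Let $U\geq0$ be a constant or a continuous superharmonic element of $\mathcal D$. If $h\leq U$ on $A$, then $h\leq U$ on $M$. This follows by testing with $(h-U-\epsilon)_+$.

\subsection{A harmonic frame}

\begin{lemma}\label{lem:tr}
Let $\phi_*\in C_c^\infty(\R^n,\operatorname{End}S_0)$ have gradient supported in $\{1/4\leq|x|\leq16\}$. At scale $j$, let $\phi=\phi_*(\cdot/L)$ and let $\psi\in\mathcal V$ solve $D\psi=(1-\chi)D\phi$. Then
\[
\int_{M\setminus E}|\nabla\psi|^2+\int_E|\nabla(\psi-\phi)|^2\lesssim L^{-1},
\]
and $|\psi-\phi|\lesssim\tau_j$ on $\{|x'|\geq\frac32w(|x|),\ |x|\geq2^{-10}r_j\}$.
\end{lemma}

We call $\psi$ the \textsl{transplant} of $\phi$.

\begin{proof}
On $E$, the difference $\eta=\psi-\phi$ satisfies $D\eta=-\chi D\phi$. Let $Z=\{|x'|\leq5,\ |t|\leq17L\}$, so that $\int_Z|\nabla\phi|^2\lesssim L^{-1}$. Let $\eta'$ be the extension of $\eta$ across the axis in $Z$. Integration by parts in $\R^n$ gives $\int\la\nabla\phi,\nabla\eta'\ra=\int\la D\phi,D\eta'\ra$, and the last integrand vanishes outside $Z$. Hence
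\[
\Big|\int_E\la\nabla\phi,\nabla\eta\ra\Big|\lesssim L^{-1/2}\|\nabla\eta\|_{L^2(E)} .
\]
On the other hand $\int_Me(\psi)=\int|D\psi|^2\leq\int_{\R^n}|\nabla\phi|^2$. Therefore
\[
\int_{M\setminus E}|\nabla\psi|^2+\int_E|\nabla\eta|^2\leq\int_Z|\nabla\phi|^2-2\int_E\la\nabla\phi,\nabla\eta\ra,
\]
which proves the first claim.

Since $w(r)/r$ is small and non-increasing, each point $x$ of the stated set is the center of a ball of radius $\simeq1$ lying in a cone in $E$ of angle $\pi/4$ and direction $x'$. The Sobolev inequality on this cone, the bound $|D\eta|\lesssim L^{-1}$ and interior estimates give the second claim.
\end{proof}

Let $\Psi_j$ be the transplant of $u_jI$. Its norm is subharmonic outside $A_j$, so $|\Psi_j|\leq1+C\tau_j$ on $M$. A subsequence converges locally to a section $\Psi$ with
\[
D\Psi=0,\qquad|\Psi|\leq1 .
\]
On $E$ put $\mathfrak p=1-\la\Psi,I\ra$, so that $2\mathfrak p=(1-|\Psi|^2)+|\Psi-I|^2$. Define
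\[
\rho_j=-\frac{\partial_ru_j}{|\mathbb S^{n-1}||x|^{n-1}},\qquad X_j=\frac{(u_{j+1}-u_j)\,x}{|\mathbb S^{n-1}||x|^n},\qquad q_j=\int\theta_j\rho_j\mathfrak p\geq0 .
\]
Here $\rho_j$ is a probability density, and $X_j$ is a gradient with divergence $\rho_j-\rho_{j+1}$. Testing $D(\Psi-I)=0$ with $\theta_j\gamma(X_j)$ gives
\begin{equation}\label{eq:dq}
q_{j+1}-q_j=\int\la\Psi-I,\gamma(\nabla\theta_j)\gamma(X_j)\ra+\int(\theta_{j+1}-\theta_j)\rho_{j+1}\mathfrak p .
\end{equation}
Both integrands are supported in $T_j$, and the right side is $O(L_j^{2-n})$. The same holds with $\Psi_m$ in place of $\Psi$ when $j\leq m-2$, and for $\Psi_m$ we have $q_{m-1}=O(\tau_m)$. Summing and letting $m\to\infty$, we obtain
\begin{equation}\label{eq:q0}
q_j\lesssim L_j^{2-n}.
\end{equation}

\subsection{The energy estimate}
In the original metric, set
\[
\cN_j=\int_M\sigma_j^2\,e(\Psi)+\int_{Q_j}|\nabla\Psi|^2,\qquad\nu_j=r_j^{2-n}\cN_j .
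\]

\begin{proposition}\label{pro:en}
We have $\sum_{i=j_0}^j\cN_i\lesssim r_j^{n-2}q_{j+4}$.
\end{proposition}

\begin{proof}
\textsl{Step 1: $\sum_i\sigma_i\lesssim1$.} At scale $i$, let $\psi$ be the transplant of $(u_{i+3}-u_{i-2})I$. Then $h=(1-2|\psi|)_+$ vanishes on $T_i$. Testing the equation of $\sigma_i$ with $h^2\sigma_i$ and using Lemma \ref{lem:tr}, we get
\[
\int h^2\sigma_i^2\leq\int\sigma_i^2|\nabla h|^2\lesssim L^{-1}+L^{-2}\int\sigma_i^2\lesssim L^{-1}.
\]
We have $h\geq1/2$ near $A_{i-4}$ and near $T_m$ for $m\geq i+7$. By subharmonicity, $\sigma_i\lesssim\tau_i$ on these sets.

Let $\Sigma_i=\sigma_i+\sigma_{i+7}+\sigma_{i+14}+\cdots$, truncated at an arbitrary fixed index, and let $a_i=\sup_M(\Sigma_i+|\Psi_{i-4}|)$. By the maximum principle, it suffices to take this supremum over $A_{i-4}\cup T_i\cup T_{i+7}\cup\cdots$.

On $A_{i-4}\cup T_i$ we have $|\Psi_{i+3}|\geq1-C\tau_i$, hence $\Sigma_{i+7}\leq a_{i+7}-1+C\tau_i$. There we also have $\sigma_i+|\Psi_{i-4}|\leq1+C\tau_i$. On the remaining sets $\sigma_i+|\Psi_{i-4}|\lesssim\tau_i$. So $a_i\leq a_{i+7}+C\tau_i$, and the claim follows because $\sum\tau_i<\infty$.

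\textsl{Step 2: a barrier.} Let $m=j+4$. Let $\tilde u$ equal $1$ on $B_{5/4}$ and $0$ outside $B_{7/4}$, and put $\phi_*=\tilde uI+x_1\gamma_1\gamma(\nabla\tilde u)$. Then $D\phi_*$ vanishes on $\{x_1=0\}$. So the transplant $\psi$ at scale $m$ satisfies, in the original metric,
\[
|D^2\psi|\lesssim r_m^{n-2}\theta_m\rho_m .
\]
Let $U\in\mathcal D$ solve $-\Delta U=|D^2\psi|$. Then $U\geq|\psi|\geq1-C\tau_m$ on $A_{m-1}$.

If $U\geq a$ on $A_i$, the maximum principle gives $U\geq a|\Psi_i|/(1+C\tau_i)$. Hence $U\geq a(1-C\tau_i)$ on $A_{i-1}\cup Q_{i-3}$. By descending induction, $U\geq1/2$ on $Q_i\supset T_i$ for $j_0\leq i\leq j$. Step 1 and the maximum principle then give $\sum_{i\leq j}\sigma_i\lesssim U$ on $M$.

The non-negative function $1-|\Psi|^2$ has Laplacian $-2e(\Psi)$, so it dominates the Green potential of $2e(\Psi)$. By the symmetry of the Green function,
\[
\sum_{i=j_0}^j\cN_i\lesssim\int Ue(\Psi)\leq\int(1-|\Psi|^2)\,|D^2\psi|\lesssim r_m^{n-2}q_m.\qedhere
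\]
\end{proof}

\subsection{The flux estimate}
The main step is an inequality in the opposite direction.

\begin{proposition}\label{pro:flux}
We have $|q_{j+1}-q_j|\lesssim L_j^{-(n+1)/2}\nu_j^{1/2}+L_j^{-1}(\nu_j+q_j)+L_j^{-n-3}$.
\end{proposition}

We work at scale $j$ throughout this subsection, so that $\cN=L^{n-2}\nu_j$. Let $c$ be the mean of $\Psi$ with respect to $\theta\rho_j\,dx$. Then
\[
|c-I|^2\leq2\la I-c,I\ra\leq4q_j,
\]
which is small by \eqref{eq:q0}. So $\Phi=\Psi c^{-1}$ is bounded, $D\Phi=0$ and $e(\Phi)\lesssim e(\Psi)$.

\begin{lemma}\label{lem:nolog}
We have $\int_T|\Phi-I|^2\lesssim\cN$.
\end{lemma}

\begin{proof}
Let $\eta=\Psi-c$. Extension across the axis and the Poincar\'e inequality give $\int_Q|\eta|^2\lesssim L^2\cN$.

Let $a(s,t)$ and $b(s,t)$ be the means of $\eta$ and of $\gamma(x'/s)\eta$ over the sphere $\{|x'|=s\}$ at height $t$. By the Poincar\'e inequality on that sphere, both $|b|^2$ and the mean of $|\eta-a|^2$ are at most $Cs^2$ times the mean of $|\nabla\eta|^2$. Averaging $D\eta=0$ and $\gamma(x'/s)D\eta=0$ over the sphere gives
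\[
\partial_sb+\tfrac{n-2}sb=-\gamma_n\partial_ta,\qquad\partial_sa=-\gamma_n\partial_tb .
\]
Hence $\partial_s(|a|^2-|b|^2)\geq2\partial_t\la\gamma_na,b\ra$.

Let $\zeta(t)$ be a cutoff equal to $1$ on $T$, supported in $\{L/4<|t|<11L/2\}$, with $|\zeta'|\lesssim L^{-1}$. For $s_1\in[1,8]$ and $s_2\in[L,2L]$,
\[
\int\zeta|a(s_1,t)|^2dt\leq\int\zeta\big(|b(s_1,t)|^2+|a(s_2,t)|^2\big)dt+2\int_1^{2L}\!\!\int|\zeta'||a||b|\,dt\,ds .
\]
Since $s\leq s^{n-2}$, the last term is $\lesssim L^{-1}\|\eta\|_{L^2(Q)}\|\nabla\eta\|_{L^2(Q)}\lesssim\cN$. Averaging in $s_1$ and $s_2$ completes the proof.
\end{proof}

The next lemma says that $G$ almost commutes with differentiation along the frame defined by $\Phi$, on all of $M$.

\begin{lemma}\label{lem:comm}
If $s$ is smooth and supported in $T$, with $|s|+|\nabla s|\lesssim1$, then
\[
\Big\|\nabla(Gs)\cdot\Phi-\sum_aG(\partial_as)\,\Phi\gamma_a\Big\|_{L^2(M)}\lesssim\cN^{1/2}.
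\]
\end{lemma}

\begin{proof}
Since $M$ is complete, $D$ is essentially self-adjoint. Its domain has the norm $\|\psi\|_1^2=\int(e(\psi)+|\psi|^2)$. Let $\mathbf G=(1+D^2)^{-1}$. We claim that if $s$ is Lipschitz and $|s|\lesssim\mathbf 1_T$, then
\begin{equation}\label{eq:res}
\|(Gs)\Phi-\mathbf G(s\Phi)\|_1\lesssim\cN^{1/2}.
\end{equation}
We may assume $s\geq0$ and $s\not\equiv0$. Then $f=Gs$ satisfies $0<f\lesssim\sigma$ and $\Delta f\leq f$. For compactly supported $\psi$, testing the last inequality with $|\psi|^2/f$ gives $\int|\nabla\log f|^2|\psi|^2\lesssim\|\psi\|_1^2$. Writing $e(\cdot,\cdot)$ for the bilinear form of $e$, the equation of $f$ gives
\[
(f\Phi,\psi)_1-\int s\la\Phi,\psi\ra=\int\big(f\,e(\Phi,\psi)-\la\nabla_{\nabla f}\Phi,\psi\ra\big).
\]
The right side is $\lesssim(\int f^2e(\Phi))^{1/2}\|\psi\|_1$, which proves \eqref{eq:res}.

Modulo errors of $L^2$ norm $\lesssim\cN^{1/2}$, we now have
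\[
\nabla(Gs)\cdot\Phi=D\big((Gs)\Phi\big)\equiv\mathbf GD(s\Phi)=\sum_a\mathbf G(\partial_as\,\gamma_a\Phi)\equiv\sum_a\mathbf G(\partial_as\,\Phi)\gamma_a\equiv\sum_aG(\partial_as)\Phi\gamma_a .
\]
The middle congruence is Lemma \ref{lem:nolog}, and the other two are \eqref{eq:res}.
\end{proof}

Set $\eps=\cN^{1/2}+L^{-7/2}$.

\begin{lemma}\label{lem:cur}
Let $\zeta=\zeta_*(t/L)$ with $\zeta_*\in C_c^\infty(\{1/2<|s|<5\})$. Then
\[
\Big|\int\zeta^6\la\Phi-I,\gamma(\nabla\theta)\gamma_n\ra\Big|\lesssim\eps(\eps+L^{-1/2}).
\]
\end{lemma}

\begin{proof}
\textsl{Step 1: lifting exponentials to $M$.} For a smooth function $\varphi$ on $\R^n$ that vanishes when $t\notin\supp\zeta$, put
\[
s_\varphi=\chi\Delta\varphi-\Delta(\chi\varphi),\qquad\hat\varphi=Gs_\varphi,\qquad d_\varphi=\hat\varphi-\chi\varphi\quad\text{on }E .
\]
The source $s_\varphi$ is supported in $T$, and
\[
\partial_as_\varphi=s_{\partial_a\varphi}+(1-\Delta)(\varphi\,\partial_a\chi)-\partial_a\chi\,(1-\Delta)\varphi .
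\]
Let $\varphi^\pm=(\zeta-\frac12x_2^2\zeta'')e^{\pm x_1}$, and let $\varphi$ be one of the functions $\partial_2^i\varphi^\pm$ with $i\leq2$. Then $\partial_1\varphi=\pm\varphi$, and $(1-\Delta)\varphi=O(L^{-4})$ on $T$. By Lemma \ref{lem:comm},
\begin{equation}\label{eq:lift}
\nabla\hat\varphi\cdot\Phi=\sum_a\big(\widehat{\partial_a\varphi}+\varphi\,\partial_a\chi\big)\Phi\gamma_a+\cR,\qquad\|\cR\|_{L^2(M)}\lesssim\eps .
\end{equation}

\textsl{Step 2: the lifts are almost Euclidean on $T$.} On $Q$, the gradient $\nabla\hat\varphi$ and the coefficients in \eqref{eq:lift} are bounded. So there
\begin{equation}\label{eq:d}
\partial_ad_\varphi=d_{\partial_a\varphi}+O(|\cR|+|\Phi-I|).
\end{equation}
For $a=1$ the main term is $\pm d_\varphi$. We integrate this equation along the segments $x\pm se_1$, $0\leq s\leq L$, starting from $x\in T\cap\{x_2\geq1\}$. These segments stay in $Q$, and
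\[
|d_\varphi(x)|\lesssim e^{-L}+\int_0^Le^{-s}\big(|\cR|+|\Phi-I|\big)(x\pm se_1)\,ds .
\]
By Lemma \ref{lem:nolog}, the translate of $\Phi-I$ has $L^2$ norm $\lesssim(1+s)\cN^{1/2}$ on $T\cap\{x_2\geq1\}$. So $d_\varphi$ has $L^2$ norm $\lesssim\eps$ on this set.

By \eqref{eq:d}, the $x'$-gradient of $e^{\mp x_1}d_\varphi$ has norm $\lesssim\eps+\|d_{\partial_2\varphi}\|_{L^2(T)}$ in $L^2(T)$. We apply the Poincar\'e inequality on the annular slices of $T$ and descend on $i$, starting from $\partial_2^3\varphi^\pm=0$. This gives $\|d_\varphi\|_{L^2(T)}\lesssim\eps$. Since $(1-\Delta)d_\varphi=O(L^{-4})$, interior estimates yield
\begin{equation}\label{eq:dH}
\|d_\varphi\|_{H^1(T')}\lesssim\eps,\qquad T'=\{2\leq|x'|\leq7,\ L/2+1\leq|t|\leq5L-1\}.
\end{equation}

\textsl{Step 3: an almost conserved current.} Let $f^\pm=\hat\varphi^\pm$, $F=f^+f^-$ and $\xi=\frac12\log|f^+/f^-|$. The function $\xi$ plays the role of $x_1$ inside the horn. We have $|f^\pm|\lesssim\sigma$, and $\xi F^2$ is a $C^1$ function of $(f^+,f^-)$ of size $\lesssim|F|$. Define
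\[
J(X)=\la X\cdot\Phi,\Phi\gamma_n\ra,\qquad\omega(X,Y)=\la Y\cdot X\cdot\Phi,\Phi\gamma_n\gamma_1\ra .
\]
Then $\Div J=0$, the form $\omega$ is antisymmetric, and $|(\Div\omega)(Y)|\lesssim|\nabla\Phi||Y\cdot\Phi|$. Consider the integrable one-form
\[
W=F^3J-3\xi F^2\,\omega(\cdot,\nabla F).
\]
With $X=F\nabla\xi=\frac12(f^-\nabla f^+-f^+\nabla f^-)$ and $Y=\nabla F$, its divergence is
\[
\Div W=3F\big(FJ(Y)-\omega(X,Y)\big)-3\xi F^2(\Div\omega)(Y).
\]
Outside $\supp(\varphi^\pm\nabla\chi)$, equation \eqref{eq:lift} gives
\[
X\cdot\Phi=F\Phi\gamma_1+\Phi\alpha_1+\cR_1,\qquad Y\cdot\Phi=\Phi\alpha_2+\cR_2 .
\]
Here $\|\cR_i\|_{L^2}\lesssim\eps$, and the $\alpha_i$ are real combinations of $\gamma_2$ and $\gamma_n$ of size $\lesssim\sigma/L$. Consequently
\[
FJ(Y)-\omega(X,Y)=\la\Phi\alpha_1+\cR_1,(\Phi\alpha_2+\cR_2)\gamma_n\gamma_1\ra .
\]
The matrix $\alpha_2\gamma_n\gamma_1\alpha_1$ is a real combination of $\gamma_1\gamma_2$ and $\gamma_1\gamma_n$, hence skew-adjoint. So $\la\Phi\alpha_1,\Phi\alpha_2\gamma_n\gamma_1\ra=0$. Since $\|\sigma/L\|_{L^2}\lesssim L^{-1/2}$ and $\|\sigma\nabla\Phi\|_{L^2}\lesssim\eps$, the integral of $|\Div W|$ outside $\supp(\varphi^\pm\nabla\chi)$ is $\lesssim\eps(\eps+L^{-1/2})$.

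\textsl{Step 4: the flux of $W$.} We write $\equiv$ for equality up to $O(\eps(\eps+L^{-1/2}))$. Let $\vartheta$ be a cutoff with bounded gradient, equal to $1$ on $\{|x'|\leq5\}\times\supp\zeta$, such that $\theta\vartheta$ is supported in $T'$. On a complete manifold, an integrable vector field with integrable divergence has total divergence zero \cite{Gaf54}. Applying this to $(1-\theta\vartheta)W$ gives $\int W(\nabla(\theta\vartheta))\equiv0$.

Where $\nabla\vartheta\neq0$ in $T'$ we have $|W|\lesssim|F|=|d_{\varphi^+}d_{\varphi^-}|$. By \eqref{eq:dH}, it follows that $\int\vartheta\,W(\nabla\theta)\equiv0$.

On $\supp(\vartheta\nabla\theta)$ we have $\chi=1$. There \eqref{eq:dH} and Lemma \ref{lem:nolog} give, in $L^2$ norms,
\[
\|F^3-\zeta^6\|+\|\nabla F\|\lesssim\eps+L^{-1/2},\qquad\|(\xi-x_1)F^2\|+\|\omega-dx_1\wedge dt\|\lesssim\eps .
\]
Therefore
\[
\int3\vartheta\,\xi F^2\omega(\nabla\theta,\nabla F)\equiv\int\vartheta\,x_1\partial_1\theta\,\partial_t(F^3)=-\int\partial_t\vartheta\,x_1\partial_1\theta\,F^3\equiv0 .
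\]
Hence $\int\vartheta F^3J(\nabla\theta)\equiv0$. The lemma follows, because
\[
J(\nabla\theta)=-2\la\Phi-I,\gamma(\nabla\theta)\gamma_n\ra+O(|\Phi-I|^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:flux}]
By Lemma \ref{lem:nolog}, $\int_T|\Psi-c|\lesssim(L\cN)^{1/2}$. So the last term of \eqref{eq:dq} is $\lesssim L^{-n}\big((L\cN)^{1/2}+Lq_j\big)$. In the first term we split
\[
\Psi-I=(c-I)+(\Phi-I)(c-I)+(\Phi-I).
\]
The constant $c-I$ contributes $\la c-I,I\ra\int(\theta-1)\Div X_j=O(L^{1-n}q_j)$. The second summand contributes $O(L^{1-n}(q_jL\cN)^{1/2})$.

For the third, note that on $T$
\[
X_j=L^{1-n}\big(y(t/L)e_n+O(L^{-1})\big),
\]
where $y$ is a fixed smooth function supported in $\{1\leq|s|\leq4\}$. Take a cutoff $\zeta_0$ equal to $1$ on $\supp y$ and a constant $b>\sup|y|$. Then $y=((y+b)^{1/6}\zeta_0)^6-(b^{1/6}\zeta_0)^6$, and Lemma \ref{lem:cur} applies to both terms. Altogether,
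\[
|q_{j+1}-q_j|\lesssim L^{1-n}\big(L^{-1/2}\cN^{1/2}+\cN+Lq_j+L^{-4}\big).
\]
Substituting $\cN=L^{n-2}\nu_j$ gives the claim.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $q_j^*=\sup_{i\geq j}q_i$ and $b_j=\sum_{i\geq j}\nu_i$. Proposition \ref{pro:en} gives $\nu_j\lesssim q_j^*$, so $b_j<\infty$ by \eqref{eq:q0}. We sum Proposition \ref{pro:flux} from $j$ to infinity, using that $q_i\to0$ and that $L_i$ grows geometrically. After absorbing the term $CL_j^{-1}q_j^*$, we get
\[
q_j^*\lesssim L_j^{-(n+1)/2}b_j^{1/2}+L_j^{-n-3}.
\]
The same bound then holds for $\sum_{i\geq j}q_i^*$. Define
\[
m_j=\sum_{i\geq0}2^{(2-n)i}\,(\cN_{j_0}+\dots+\cN_{j+i}),\qquad\cQ_j=\frac{r_j^3}{w_j^{n+1}}=L_j^{n+1}r_j^{2-n}.
\]
Then $m_j-m_{j-1}=r_j^{n-2}b_j\geq0$, and $m_j\lesssim r_j^{n-2}\sum_{i\geq j}q_i^*$ by Proposition \ref{pro:en}. Hence
\[
m_j\lesssim\Big(\frac{m_j-m_{j-1}}{\cQ_j}\Big)^{1/2}+\frac1{L_j^2\cQ_j}.
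\]
Suppose that $\cN_{j_0}>0$. Then $m_j\geq m_{j_0}>0$, and the last inequality gives
\[
\cQ_j\lesssim\frac1{m_{j-1}}-\frac1{m_j}+\frac1{L_j^2\,m_{j_0}} .
\]
So $\sum_j\cQ_j<\infty$. This is equivalent to \eqref{eq:W}, which fails by assumption.

Thus $\cN_{j_0}=0$. Since $\sigma_{j_0}>0$ on $M$, the section $\Psi$ is parallel. By \eqref{eq:q0} it equals $I$ outside the horn. So $S$ has a parallel frame and $g$ is flat. Finally, $M$ contains a solid cone, and a complete flat manifold with volume growth of order $n$ is $\R^n$.
\end{proof}

\end{document}
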